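\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[utf8]{inputenc}
\usepackage{xspace}
\usepackage[colorlinks]{hyperref}

\title[Cube complexes and Cartan subalgebras]{CAT(0) cube complexes, relative hyperbolicity and Cartan subalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exs}[thm]{Example}

\newcommand{\cat}{{\upshape CAT($0$)}\xspace}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Eb}{\mathbb{E}}
\newcommand{\fh}{\mathfrak{h}}
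\newcommand{\fk}{\mathfrak{k}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\acts}{\curvearrowright}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\begin{abstract}
We locate the regular amenable subalgebras of crossed products by groups acting on \cat cube complexes. Suppose that a countable group $G$ acts essentially on a finite dimensional \cat cube complex, with no finite orbit in the complex or at infinity. We prove that every regular amenable subalgebra of a tracial crossed product $B\rtimes G$ embeds, in the sense of Popa, into the crossed product by the common stabilizer of any finite set of hyperplanes. If one such stabilizer is finite, then every group measure space factor of $G$ has a unique Cartan subalgebra.

The same method gives uniqueness of Cartan subalgebras for all non-elementary relatively hyperbolic groups, with arbitrary peripheral subgroups. Both results come from a location theorem for groups acting on graphs, which places no approximation hypothesis on the vertex stabilizers.
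\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A von Neumann subalgebra $A$ of a tracial von Neumann algebra $M$ is called \textbf{regular} if the unitaries normalizing $A$ generate $M$, and a \textbf{Cartan subalgebra} if it is also maximal abelian. The basic example is $L^\infty(\Omega)\subseteq L^\infty(\Omega)\rtimes G$, for a free ergodic probability measure preserving (p.m.p.) action of a countable group $G$. This inclusion remembers exactly the orbit equivalence relation of the action \cite{FM}. The factor alone may remember less, since it can contain non-conjugate Cartan subalgebras \cite{CJ}. The group $G$ is \textbf{Cartan-rigid} if, for every such action, $L^\infty(\Omega)$ is the only Cartan subalgebra up to unitary conjugacy.

Building on work of Ozawa and Popa \cite{OP} and of Chifan and Sinclair \cite{ChS}, Popa and Vaes proved that non-abelian free groups and non-elementary hyperbolic groups are Cartan-rigid \cite{PV1,PV2}. Boutonnet, Ioana and Peterson extended this to all weakly amenable properly proximal groups \cite{BIP}. Weak amenability passes to subgroups, so it can fail for a group acting on a very simple space merely because of a point stabilizer. We show that for two large classes of actions this failure is harmless.

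\subsection{Groups acting on \cat cube complexes}

Duchesne, Tucker-Drob and Wesolek \cite[Theorem 1.4]{DTW} located the conjugation invariant means of a group acting essentially and non-elementarily on an irreducible finite dimensional \cat cube complex: they live on the point stabilizers of an invariant convex set. Their theorem requires neither a proper action nor a locally finite complex. Our first result locates regular amenable subalgebras in the same generality. The symbol $\prec_M$ denotes Popa's intertwining relation, and $G_{\hat\fh}$ is the stabilizer of a hyperplane $\hat\fh$.

\begin{thm}[Theorem~\ref{thm:cube}]\label{thm:cubeintro}
Let a countable group $G$ act essentially on a finite dimensional \cat cube complex $X$, with no finite orbit in $X\cup\partial X$. Let $G\acts(B,\tau)$ be a trace preserving action, and let $A\subseteq M=B\rtimes G$ be regular and amenable relative to $B$. Then
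\[
A\prec_M B\rtimes\big(G_{\hat\fh_1}\cap\dots\cap G_{\hat\fh_n}\big)
\]
for all hyperplanes $\hat\fh_1,\dots,\hat\fh_n$ of $X$.
\end{thm}

\begin{cor}[Corollary~\ref{cor:cube}]\label{cor:cubeintro}
If, in addition, some finite set of hyperplanes has finite common stabilizer, then $G$ is Cartan-rigid and $L(G)$ has no Cartan subalgebra.
\end{cor}

For amalgamated free products, Corollary~\ref{cor:cubeintro} is a theorem of Ioana \cite{Io}; see Vaes \cite{Va} for HNN-extensions and for general normalizers. Those proofs use the splitting to embed $M$ into a crossed product by a free group. Proper actions on cube complexes are covered by \cite{BIP,HHL}, since the group is then weakly amenable \cite{GH,Miz}. Example~\ref{ex:coxeter} gives groups which satisfy our hypotheses, do not split, and are not weakly amenable.

\subsection{Relatively hyperbolic groups}

The method also applies to actions on fine hyperbolic graphs.

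\begin{thm}[Theorem~\ref{thm:relhyp}]\label{thm:relhypintro}
Let $G$ be a countable non-elementary relatively hyperbolic group, let $G\acts(B,\tau)$ be a trace preserving action, and let $A\subseteq M=B\rtimes G$ be regular and amenable relative to $B$. Then $A\prec_M B$. In particular, $G$ is Cartan-rigid and $L(G)$ has no Cartan subalgebra.
\end{thm}

Chifan, Ioana and Kida \cite{CIK} obtained Cartan-rigidity when the peripheral subgroups are finitely generated and residually finite, by passing to hyperbolic quotients. In Theorem~\ref{thm:relhypintro} the peripheral subgroups are arbitrary countable groups.

For the groups in Corollary~\ref{cor:cubeintro} and Theorem~\ref{thm:relhypintro}, it follows that the factor of any free ergodic p.m.p.\ action determines its orbit equivalence relation.

\subsection{The location theorem}

Both results are deduced from Theorem~\ref{thm:location}, which concerns a group acting on a graph. Its proof follows the outline of \cite{OP,PV2}. One first finds normal states which are almost invariant under the normalizer of $A$. One then asks where their vectors sit in the graph. If they escape to infinity, there is an invariant mean at infinity; if they do not, then $A$ intertwines into a stabilizer.

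In \cite{PV2} the states live on an algebra of the form $N\mathbin{\bar\otimes}L(G)$, and the position of a vector is read from its Fourier coefficients. This description is lost when the stabilizers are large. We work instead in the von Neumann algebra $\cN$ generated by the universal $M$-$A$-bimodule. Each subgroup $L\leq G$ gives a normal, usually non-faithful, conditional expectation on $\cN$. The key observation is that their supports satisfy $p_Lp_{L'}=p_{L\cap L'}$ (Lemma~\ref{lem:support}). The supports attached to vertex stabilizers therefore describe a random set of vertices, which behaves like a fixed point set. Projecting a base point to this set produces a notion of position on the standard form of $\cN$ (Proposition~\ref{prop:position}).

To find states for which the random set is nonempty, we factor the kernels $r^{d(x,y)}$ through a permutation representation, equivariantly over a compact boundary. Amenability of $A$ lets us use the boundary as a parameter, much as in \cite{BC}, and an extremal argument of Ozawa \cite{Oz12} gives almost invariance.

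\section{Preliminaries}\label{sec:prelim}

Groups are countable and subalgebras are unital. We fix a trace preserving action $G\acts(B,\tau)$ and put $M=B\rtimes G$, with canonical unitaries $u_g$. Let $M_0$ be the linear span of the elements $bu_g$. For $L\leq G$, let $E_L$ be the trace preserving conditional expectation onto $M_L=B\rtimes L$. Given a von Neumann subalgebra $A\subseteq M$, we write $\cU(A)$ for its unitary group and $\cG$ for the group of unitaries of $M$ normalizing $A$.

We use Popa's criterion \cite[Section 2]{Po2} as a definition: $A\prec_M M_L$ means that there is no net $(a_j)$ in $\cU(A)$ with $\|E_L(xa_jy)\|_2\to0$ for all $x,y\in M$. Two Cartan subalgebras $A,B$ of a separable $\mathrm{II}_1$ factor $M$ with $A\prec_M B$ are unitarily conjugate \cite[Theorem A.1]{Po1}.

The algebra $A$ is \textbf{amenable relative to $B$} if there is a conditional expectation $\Phi\colon\langle M,e_B\rangle\to A$ whose restriction to $M$ preserves the trace \cite[Theorem 2.1]{OP}. This holds whenever $A$ is amenable. The basic construction $\langle M,e_B\rangle$ contains a copy of $\ell^\infty(G)$, through $f\mapsto\sum_gf(g)u_ge_Bu_g^*$. This copy commutes with $B$, and $\Ad u_g$ acts on it by left translation.

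A kernel $k$ on a set $V$ is a \textbf{Schur multiplier} if $k(x,y)=\langle\xi(x),\eta(y)\rangle$ for bounded maps $\xi,\eta$ into a Hilbert space. If $G$ acts on $V$ preserving $k$, and $o\in V$, then $bu_g\mapsto k(go,o)bu_g$ extends to a normal map $M\to M$ of norm at most $\sup\|\xi\|\sup\|\eta\|$; see \cite[Appendix D]{BO}.

Let $\cN$ be any von Neumann algebra, in standard form on $\cH$ with conjugation $J$ \cite{Haa}. We write $R(T)\xi=\xi T=JT^*J\xi$ for the right action. Each normal positive functional $\omega$ is represented by a unique vector $\xi_\omega$ in the positive cone, and
\begin{equation}\label{eq:PS}
\|\xi_\omega-\xi_{\omega'}\|^2\leq\|\omega-\omega'\|.
\end{equation}
The closure of $\cN\xi_\omega$ is $\cH s$, where $s$ is the support of $\omega$. Every automorphism $\beta$ of $\cN$ is implemented by a canonical unitary, which commutes with $J$ and sends $\xi_\omega$ to $\xi_{\omega\circ\beta^{-1}}$. For $\beta=\Ad u$ this unitary is $\xi\mapsto u\xi u^*$.

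The \textbf{support} of a normal conditional expectation $\Eb$ on $\cN$ is the projection $q\in\cN$ such that, for $T\geq0$, we have $\Eb(T)=0$ if and only if $Tq=0$.

\begin{lem}\label{lem:expectation}
Let $\Eb\colon\cN\to\cN_1$ be a normal conditional expectation with support $q$. Let $\cH_\Eb$ be the closed span of the vectors $\xi_\omega$ with $\omega=\omega\circ\Eb$. Then:
\begin{enumerate}
\item $q$ commutes with $\cN_1$, and $\cH_\Eb$ is invariant under the left and right actions of $\cN_1$;
\item $\langle T\xi,\eta\rangle=\langle\Eb(T)\xi,\eta\rangle$ for $T\in\cN$ and $\xi,\eta\in\cH_\Eb$;
\item the closed span of $\cN\cH_\Eb$ is $\cH q$.
\end{enumerate}
\end{lem}

\begin{proof}
The left ideal $\cN(1-q)=\{T:\Eb(T^*T)=0\}$ is a right $\cN_1$-module, so $q$ commutes with $\cN_1$. The map $T\mapsto\Eb(T)q$ is a faithful normal conditional expectation of $q\cN q$ onto $\cN_1q$, and $q\cH q$ is the standard form of $q\cN q$ \cite[Lemma 2.6]{Haa}. A faithful normal expectation embeds the standard form of its range as a sub-bimodule, compatibly with the positive cones \cite[Section IX.4]{Tak}. Here this sub-bimodule is $\cH_\Eb$, which gives (1) and (2). The supports of the $\Eb$-invariant normal states have supremum $q$, which gives (3).
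\end{proof}

\section{The location theorem}

\subsection{Statement}

In this section $G$ acts on a connected graph with countable vertex set $V$, path metric $d$ and base vertex $o$. We consider three conditions on the action.

\begin{defn}\label{def:factorization}
The action has a \textbf{boundary factorization} if the following hold.
\begin{enumerate}
\item For each $k$, the indicator function of $\{(x,y):d(x,y)=k\}$ is a Schur multiplier.
\item There are a nonempty compact Hausdorff $G$-space $Z$, a countable $G$-set $Y$ each of whose stabilizers has a finite orbit on $V$, and a constant $C$, with the following property. For each $r\in(0,1)$ there are $G$-equivariant maps $\zeta_r^\pm\colon Z\times V\to\ell^2(Y)$, with real valued Borel coordinates, such that $\|\zeta_r^\pm\|\leq C$ and
\[
\langle\zeta_r^+(z,x),\zeta_r^-(z,y)\rangle=r^{d(x,y)}\qquad(z\in Z,\ x,y\in V).
\]
\end{enumerate}
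\end{defn}

\begin{defn}
A set $S\subseteq V$ is \textbf{saturated} if, for all $n\geq1$ and $v_1,\dots,v_n\in S$, it contains every vertex with finite orbit under $G_{v_1}\cap\dots\cap G_{v_n}$. The action \textbf{has gates} if, for every nonempty saturated $S$, each vertex $x$ has a unique nearest point $\pi_S(x)$ in $S$, and $\pi_S$ is $1$-Lipschitz.
\end{defn}

\begin{defn}
A bounded function $f$ on $V$ is \textbf{slowly oscillating} if $f(x)-f(y)\to0$ as $d(o,x)\to\infty$, uniformly over adjacent vertices $x,y$. A \textbf{mean at infinity} is a state on the C$^*$-algebra of slowly oscillating functions which vanishes on functions of bounded support.
\end{defn}

The absence of an invariant mean at infinity is a relative version of proper proximality \cite{BIP}.

\begin{thm}[Location theorem]\label{thm:location}
Suppose that the action has a boundary factorization, has gates, and has no $G$-invariant mean at infinity. Let $A\subseteq M$ be regular and amenable relative to $B$. Then there is a $G$-invariant Borel probability measure $\lambda$ on the nonempty saturated subsets of $V$ with the following property. If $F\subseteq V$ is finite and $\lambda(\{S:F\subseteq S\})>0$, then $A\prec_M M_L$ for every $L\leq G$ containing a finite index subgroup of $\bigcap_{v\in F}G_v$.
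\end{thm}

We assume these hypotheses for the rest of the section.

\subsection{Supports of conditional expectations}

Form the direct sum of one copy of each cyclic Hilbert $M$-$A$-bimodule, and let $\cN$ be the von Neumann algebra generated by the two actions. We write $x$ for the left action of $x\in M$ and $a^\op$ for the right action of $a\in A$. Hilbert $M$-$A$-bimodules are the same thing as normal representations of $\cN$. The elements $bu_ga^\op$ span a $\sigma$-weakly dense $*$-subalgebra of $\cN$.

By universality, each $u\in\cG$ gives automorphisms $\beta_u$ and $\alpha_u$ of $\cN$, with
\[
\beta_u(xa^\op)=x(uau^*)^\op,\qquad \alpha_u=\Ad u\circ\beta_u .
\]
For $L\leq G$, let $\cN_L$ be generated by $M_L$ and $A^\op$. There is a normal conditional expectation
\[
\Eb_L\colon\cN\to\cN_L,\qquad\Eb_L(xa^\op)=E_L(x)a^\op .
\]
Indeed, if $\cK$ is the bimodule defining $\cN$, we represent $\cN$ on $L^2(M)\otimes_{M_L}\cK$ and compress to $1\otimes\cK$. These expectations commute with the $\beta_u$ and satisfy $\Eb_L\Eb_{L'}=\Eb_{L\cap L'}$. Let $p_L$ be the support of $\Eb_L$.

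\begin{lem}\label{lem:support}
Let $L,L'\leq G$.
\begin{enumerate}
\item $p_L$ commutes with $B$ and $A^\op$, is fixed by every $\beta_u$, and satisfies $u_gp_Lu_g^*=p_{gLg^{-1}}$.
\item $p_Lp_{L'}=p_{L\cap L'}$.
\item If $L'$ is a finite index subgroup of $L$, then $p_{L'}=p_L$.
\end{enumerate}
\end{lem}

\begin{proof}
(1): This follows from Lemma~\ref{lem:expectation} and the equivariance of $\Eb_L$.

(2): Put $K=L\cap L'$. Since $\Eb_K=\Eb_K\Eb_L$, we have $p_K\leq p_L$, and likewise $p_K\leq p_{L'}$. Let $q=p_{L'}-p_K$ and $y=\Eb_L(q)\geq0$. Then $\Eb_{L'}(y)=\Eb_K(q)=0$, so $yp_{L'}=0$ and hence $yq=0$. Applying $\Eb_L$ gives $y^2=0$. Thus $\Eb_L(q)=0$, which means $qp_L=0$, as required.

(3): Let $g_1,\dots,g_n$ represent $L/L'$. Every $T\in\cN_L$ equals $\sum_iu_{g_i}\Eb_{L'}(u_{g_i}^*T)$, because this holds on a dense subalgebra. By the Cauchy--Schwarz inequality, $\Eb_{L'}$ is therefore faithful on $\cN_L$. So $\Eb_{L'}=\Eb_{L'}\Eb_L$ and $\Eb_L$ vanish on the same positive elements.
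\end{proof}

Write $p_v=p_{G_v}$ for $v\in V$, and put
\[
p=\bigvee_{v\in V}p_v .
\]
By Lemma~\ref{lem:support}, $p$ is central in $\cN$ and fixed by every $\alpha_u$. Moreover $p_L\leq p$ whenever $L$ has a finite orbit on $V$. The commuting projections $p_v$ have a joint spectral measure $\mathsf P$ on the compact space of subsets of $V$, with $\mathsf P(\{S:v\in S\})=p_v$. By the same lemma, $\mathsf P$ is $G$-equivariant and is carried by the saturated sets. The projection $p$ corresponds to the nonempty sets.

From now on, $\cH$ is the standard form of $\cN$, and $\cH_L=\cH_{\Eb_L}$. We denote by $W_u$ the canonical implementation of $\beta_u$. It commutes with the left and right actions of $M$, and it preserves each $\cH_L$.

\begin{lem}\label{lem:intertwine}
If $p_L$ acts nontrivially on the $M$-$A$-bimodule $L^2(M)$, then $A\prec_M M_L$.
\end{lem}

\begin{proof}
Suppose that $A\not\prec_M M_L$, and let $(a_j)$ be a net witnessing this. Put $U_j=a_j(a_j^*)^\op$. For $x,y\in M$ and $\xi,\eta\in\cH_L$,
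\[
|\langle U_jx\xi,y\eta\rangle|=|\langle(a_j^*)^\op E_L(y^*a_jx)\xi,\eta\rangle|\leq\|E_L(y^*a_jx)\xi\|\,\|\eta\|\longrightarrow0 .
\]
So $U_j\to0$ weakly on $\cH p_L$. This space is a faithful normal module over $\cN q$, where $q$ is the central support of $p_L$. Hence $U_jq\to0$ $\sigma$-weakly. Each $U_j$ fixes the cyclic vector $1\in L^2(M)$, so $q$ vanishes on $L^2(M)$.
\end{proof}

\subsection{Positions in the standard form}

For a function $f$ on $V$, let $\Lip(f)$ be its Lipschitz constant.

\begin{prop}\label{prop:position}
There is a $*$-homomorphism $Q\colon\ell^\infty(V)\to B(\cH)$, with $Q(1)=p$, such that:
\begin{enumerate}
\item $u_gQ(f)u_g^*=Q(g\cdot f)$, and $Q(f)$ commutes with $B$, $A^\op$, $R(B)$ and all $W_u$;
\item $\|[Q(f),R(u_h)]\|\leq d(o,ho)\Lip(f)$ for all $h\in G$.
\end{enumerate}
\end{prop}

\begin{proof}
For a coset $\kappa=gL$ of an arbitrary subgroup, let $e(\kappa)$ be the projection onto $u_g\cH_L$. Put $e(\emptyset)=0$. By Lemma~\ref{lem:expectation}, $e(\kappa)$ is well defined and commutes with $B$, $A^\op$, $R(B)$ and all $W_u$. The same lemma gives an orthogonal decomposition
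\begin{equation}\label{eq:cosets}
\sum_{\kappa\in G/L}e(\kappa)=R(p_L).
\end{equation}
Since $u_h\cH_Lu_h^*=\cH_{hLh^{-1}}$, we have
\begin{equation}\label{eq:translate}
u_he(\kappa)u_h^*=e(h\kappa),\qquad R(u_h)e(\kappa)R(u_h)^*=e(\kappa h).
\end{equation}
Also $\cH_K\subseteq\cH_L$ for $K\leq L$, so $e$ is monotone. We claim that
\begin{equation}\label{eq:product}
e(\kappa)e(\kappa')=e(\kappa\cap\kappa').
\end{equation}
Let $\kappa\in G/L$, $\kappa'\in G/L'$ and $K=L\cap L'$. Let $e_K(\kappa)\leq e(\kappa)$ be the sum of the projections attached to the $K$-cosets inside $\kappa$, and define $e_K(\kappa')$ similarly. By \eqref{eq:cosets}, the projections $e(\kappa)-e_K(\kappa)$ sum, over $\kappa\in G/L$, to $R(p_L-p_K)$. By Lemma~\ref{lem:support}, this is orthogonal to $R(p_{L'})\geq e(\kappa')$. The same holds with $L$ and $L'$ exchanged. Hence $e(\kappa)e(\kappa')=e_K(\kappa)e_K(\kappa')$, which is \eqref{eq:product}.

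The $e(\kappa)$ thus generate an abelian von Neumann algebra. By \eqref{eq:cosets}, it contains the right action of every spectral projection of $\mathsf P$. For vertices $x,v,w$, define
\[
p^x_v=\mathsf P(\{S\neq\emptyset:\pi_S(x)=v\}),\qquad
Q^x_w=\sum_{v\in V}e(\{g:gv=w\})\,R(p^x_v).
\]
We have $p^x_v\leq p_v$ and $\sum_vp^x_v=p$. So for fixed $x$ the $Q^x_w$ are pairwise orthogonal projections, with sum $R(p)=p$. Put $Q^x(f)=\sum_wf(w)Q^x_w$ and $Q=Q^o$. Then (1) follows from the properties of the $e(\kappa)$.

We have $u_h^*p^o_vu_h=p^{h^{-1}o}_{h^{-1}v}$ and $\{g:gv=w\}h=\{g:gh^{-1}v=w\}$. By \eqref{eq:translate},
\[
R(u_h)Q^o(f)R(u_h)^*=Q^{h^{-1}o}(f).
\]
Suppose that $Q^o_wQ^x_{w'}\neq0$. By \eqref{eq:product}, there are vertices $v,v'$ with $p^o_vp^x_{v'}\neq0$, and an element $g$ with $gv=w$ and $gv'=w'$. Then $v=\pi_S(o)$ and $v'=\pi_S(x)$ for some saturated set $S$, so
\[
d(w,w')=d(v,v')\leq d(o,x).
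\]
Since the two families of projections commute, $\|Q^o(f)-Q^x(f)\|\leq d(o,x)\Lip(f)$. Taking $x=h^{-1}o$ proves (2).
\end{proof}

\subsection{Almost invariant states}

Let $\varphi_r\colon M\to M$ be the normal map with $\varphi_r(bu_g)=r^{d(o,go)}bu_g$. Then $\|\varphi_r\|\leq C^2$, and $\|\varphi_r(x)-x\|_2\to0$ as $r\to1$, for each $x\in M$.

\begin{lem}\label{lem:kernel}
There is an $M$-$A$-bimodule $\cK$, on which $p$ acts as the identity, with the following property. For each $r\in(0,1)$ there are vectors $\xi_t,\eta_s\in\cK$ of norm at most $C$, indexed by $s,t\in\cG$, such that
\[
\langle x\xi_ta,\eta_s\rangle=\tau\big(s^*\varphi_r(sxt^*)ta\big)\qquad(x\in M,\ a\in A).
\]
\end{lem}

\begin{proof}
Let $\Phi\colon\langle M,e_B\rangle\to A$ be as in Section~\ref{sec:prelim}, and let $\cL$ be the GNS space of $\tau\circ\Phi$. Right multiplication gives a normal right action of $A$ on $\cL$, and $\cL$ contains $L^2(M)$ as an $M$-$A$-bimodule. An orbit map $G\to Z$ gives an equivariant homomorphism $C(Z)\to\ell^\infty(G)$. So the bounded Borel functions on $Z$ act on $\cL$, covariantly for $G$, and commuting with $B$ and with the right action of $A$.

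Let $\rho$ be the representation of $M_0$ on $\cL\otimes\ell^2(Y)$ given by $\rho(bu_g)(\eta\otimes\delta_y)=bu_g\eta\otimes\delta_{gy}$. Define right $A$-linear operators of norm at most $C$ by
\[
\Theta^\pm\colon\cL\to\cL\otimes\ell^2(Y),\qquad
\Theta^\pm\eta=\sum_{y\in Y}\zeta_r^\pm(\cdot,o)(y)\,\eta\otimes\delta_y .
\]
By equivariance, $\rho(u_g)\Theta^+\eta=\sum_y\zeta_r^+(\cdot,go)(y)\,u_g\eta\otimes\delta_y$. Therefore
\begin{equation}\label{eq:dilation}
(\Theta^-)^*\rho(x)\Theta^+=\varphi_r(x)\qquad(x\in M_0).
\end{equation}

The representation $\rho$ need not extend normally to $M$. Let $\cK$ be its normal part, consisting of the vectors $\eta$ for which $x\mapsto\langle\rho(x)\eta,\eta\rangle$ extends to a normal functional on $M$. The projection $c$ onto $\cK$ is central in $\rho(M_0)''$, so $\cK$ is an $M$-$A$-bimodule. A matrix coefficient of $\rho$ which extends normally to $M$ is unchanged when both vectors are projected by $c$. Hence \eqref{eq:dilation} gives
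\[
\langle x(c\Theta^+t)a,c\Theta^-s\rangle=\tau(s^*\varphi_r(x)ta),
\]
first for $x\in M_0$ and then for $x\in M$. The vectors $\xi_t=t^*(c\Theta^+t)$ and $\eta_s=s^*(c\Theta^-s)$ have the required coefficients.

It remains to see that $p$ is the identity on $\cK$. Let $\eta\in\cK$, and let $e_y$ be the projection onto $\cL\otimes\delta_y$. For $x\in M_0$, the operator $\rho(E_{G_y}(x^*x))$ is positive and commutes with $e_y$. Thus
\[
\|\rho(x)e_y\eta\|^2=\langle\rho(E_{G_y}(x^*x))e_y\eta,e_y\eta\rangle\leq\langle\rho(E_{G_y}(x^*x))\eta,\eta\rangle .
\]
A positive functional dominated by a normal one is normal, so $e_y\eta\in\cK$. Its vector functional on $\cN$ vanishes on $bu_ga^\op$ for $g\notin G_y$, and is therefore $\Eb_{G_y}$-invariant. So $e_y\eta$ is fixed by $p_{G_y}\leq p$. Summing over $y$ gives $p\eta=\eta$.
\end{proof}

The next proposition is our form of weak compactness. The first half of its proof adapts the argument of \cite{Oz12}; compare \cite{PV1}.

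\begin{prop}\label{prop:states}
There is a net $(\omega_i)$ of normal states on $\cN$, with $\omega_i(p)=1$, such that for all $x\in M$, $a\in\cU(A)$ and $u\in\cG$,
\[
\omega_i(x)\to\tau(x),\qquad\omega_i(a^*a^\op)\to1,\qquad\|\omega_i\circ\alpha_u-\omega_i\|\to0 .
\]
\end{prop}

\begin{proof}
By a \emph{kernel} we mean a map $K\colon\cG\times\cG\to\cN_*$ of the form $K(s,t)(T)=\langle T\xi_t,\eta_s\rangle$, for bounded families of vectors in a bimodule on which $p=1$, such that
\begin{equation}\label{eq:kernel}
K(su,tu)=K(s,t)\circ\alpha_u,\qquad K(s,ta)(T)=K(s,t)(Ta^*a^\op)
\end{equation}
for $u\in\cG$ and $a\in\cU(A)$. Let $\|K\|$ be the infimum of $\sup_t\|\xi_t\|\sup_s\|\eta_s\|$ over all such representations. Call a net of kernels \emph{admissible} if $K_i(s,t)(x)\to\tau(x)$ for all $s,t\in\cG$ and $x\in M$.

The coefficients in Lemma~\ref{lem:kernel} satisfy \eqref{eq:kernel}, by direct substitution. As $r\to1$, they form an admissible net of kernels of norm at most $C^2$. Let $\Lambda\in[1,C^2]$ be the infimum of $\limsup_i\|K_i\|$ over all admissible nets. A diagonal argument gives an admissible net $(K_i)$, represented by vectors $\xi^i_t,\eta^i_s$ of norm at most $\Lambda^{1/2}+o(1)$.

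Fix $u\in\cG$. The kernels $\frac12(K_i(s,t)+K_i(s,ut))$ again form an admissible net, and so does each subnet. By minimality of $\Lambda$, there are $t_i\in\cG$ with $\frac12\|\xi^i_{t_i}+\xi^i_{ut_i}\|\to\Lambda^{1/2}$. The parallelogram law gives $\|\xi^i_{t_i}-\xi^i_{ut_i}\|\to0$. Using \eqref{eq:kernel}, we obtain
\[
\sup_s\|K_i(s,1)-K_i(s,u)\|=\sup_s\|K_i(s,t_i)-K_i(s,ut_i)\|\longrightarrow0 .
\]
In the same way $\sup_t\|K_i(1,t)-K_i(u,t)\|\to0$. In particular, $K_i(u,u)-K_i(1,1)$ and $K_i(1,a)-K_i(1,1)$ tend to zero in norm. So a weak$^*$ cluster point $\mu\in\cN^*$ of $K_i(1,1)$ restricts to $\tau$ on $M$ and satisfies
\begin{equation}\label{eq:invariance}
\mu(pT)=\mu(T),\qquad\mu\circ\alpha_u=\mu,\qquad\mu(Ta^*a^\op)=\mu(T).
\end{equation}

We now replace $\mu$ by a state. Its absolute value $|\mu|$ is the unique positive functional of norm $\|\mu\|$ with $|\mu(T)|^2\leq\|\mu\|\,|\mu|(T^*T)$. It has the form $|\mu|(T)=\mu(wT)$ for some $w\in\cN^{**}$. Hence $|\mu|$ also satisfies \eqref{eq:invariance}.

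Let $q\in M^{**}\subseteq\cN^{**}$ be the central projection of $M^{**}$ which carries the normal functionals. It commutes with $M$ and $A^\op$ and is fixed by each $\alpha_u$. So $\nu=|\mu|(q\,\cdot\,q)$ satisfies \eqref{eq:invariance} and is normal on $M$. It is faithful on $M$, because
\[
|\tau(x)|^2=|\mu(xq)|^2\leq\|\mu\|\,\nu(x^*x)\qquad(x\in M).
\]
Since $\nu|_M$ is invariant under $\cG$, which generates $M$, we have $\nu|_M=\tau(h\,\cdot)$ for an injective positive $h$ affiliated with the center of $M$. Put $h_n=h^{-1/2}1_{[1/n,\infty)}(h)$. Any weak$^*$ cluster point $\omega$ of $\nu(h_n\cdot h_n)$ is a state which satisfies \eqref{eq:invariance} and restricts to $\tau$ on $M$.

Finally, approximate $\omega$ in the weak$^*$ topology by normal states $\omega_i$ with $\omega_i(p)=1$. Then $\omega_i\circ\alpha_u-\omega_i\to0$ weakly in $\cN_*$ for all $u$. By the Hahn--Banach theorem, suitable convex combinations converge in norm.
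\end{proof}

\subsection{Proof of the location theorem}

\begin{proof}[Proof of Theorem~\ref{thm:location}]
Take $(\omega_i)$ as in Proposition~\ref{prop:states}, and pass to a universal subnet. Put $\xi_i=\xi_{\omega_i}\in p\cH$. For $x\in M$, both $\|x\xi_i\|$ and $\|\xi_ix\|$ tend to $\|x\|_2$. For $a\in\cU(A)$ and $u\in\cG$, we have, using \eqref{eq:PS},
\begin{equation}\label{eq:vectors}
\|a\xi_i-a^\op\xi_i\|\to0,\qquad\|u(W_u\xi_i)u^*-\xi_i\|\to0 .
\end{equation}

\emph{Step 1: the vectors $\xi_i$ do not escape to infinity.} Let $\mathcal E$ be the C$^*$-algebra of bounded sequences $T=(T_n)$ in $B(\cH)$ such that each $T_n$ commutes with all $W_u$, and $\|[T_n,R(y)]\|\to0$ for all $y\in M_0$. It contains $M$ as constant sequences. Fix a free ultrafilter on $\mathbb N$ and define a state on $\mathcal E$ by
\[
\Psi(T)=\lim_n\lim_i\langle T_n\xi_i,\xi_i\rangle .
\]
Then $\Psi|_M=\tau$. Let $u\in\cG$ and $T'=u^*Tu$. By \eqref{eq:vectors},
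\[
\Psi(T)=\lim_n\lim_i\langle T'_n(\xi_iu^*),\xi_iu^*\rangle .
\]
Choose $y\in M_0$ with $\|y\|\leq1$ and $\|y-u^*\|_2\leq\varepsilon$. Replacing $u^*$ by $y$ changes the right side by at most $2\varepsilon\|T\|$. Since $T'\in\mathcal E$, the new expression equals $\lim_n\lim_i\langle T'_n\xi_i,\xi_iyy^*\rangle$. This is within $2\varepsilon\|T\|$ of $\Psi(T')$, as $\|yy^*-1\|_2\leq2\varepsilon$. Hence $\Psi(u^*Tu)=\Psi(T)$. Both $|\Psi(xT)|$ and $|\Psi(Tx)|$ are at most $\|x\|_2\|T\|$, and the span of $\cG$ is $\|\cdot\|_2$-dense in $M$. Therefore $\Psi(xT)=\Psi(Tx)$ for all $x\in M$.

Let $\chi_n\colon V\to[0,1]$ be the function which is $0$ on the ball of radius $n$ about $o$, is $1$ outside the ball of radius $2n$, and is affine in $d(o,\cdot)$ in between. If $f$ is slowly oscillating, then $\Lip(f\chi_n)\to0$. By Proposition~\ref{prop:position}, the sequence $T^f=(Q(f\chi_n))_n$ lies in $\mathcal E$. Since $\|g\cdot\chi_n-\chi_n\|_\infty\to0$, the sequence $u_gT^fu_g^*-T^{g\cdot f}$ tends to zero in norm. Thus $f\mapsto\Psi(T^f)$ is a $G$-invariant positive functional which vanishes on functions of bounded support. By hypothesis it is zero.

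Taking $f=1$, we conclude that for every $\varepsilon>0$ there is a ball about $o$, of some radius $N$, whose indicator function has image $Q_0$ under $Q$ satisfying
\begin{equation}\label{eq:tight}
\lim_i\|\xi_i-Q_0\xi_i\|\leq\varepsilon .
\end{equation}

\emph{Step 2: $\tau(\varphi_r(a)a^*)\to1$ as $r\to1$, uniformly in $a\in\cU(A)$.} Fix $\varepsilon$, $N$ and $Q_0$ as in \eqref{eq:tight}. Let $\sigma_k\colon M\to M$ be the bounded normal map given by the indicator function of $\{d=k\}$. We have $Q_0bu_gQ_0=0$ when $d(o,go)>2N$. So
\[
Q_0(\varphi_r(x)-x)Q_0=\sum_{k\leq2N}(r^k-1)\,Q_0\sigma_k(x)Q_0
\]
for $x\in M_0$, and by normality for $x\in M$. For $a\in\cU(A)$, \eqref{eq:vectors} gives
\[
\tau(\varphi_r(a)a^*)-1=\lim_i\langle(\varphi_r(a)-a)\xi_i,a^\op\xi_i\rangle .
\]
As $a^\op$ commutes with $Q_0$, it follows that
\[
|\tau(\varphi_r(a)a^*)-1|\leq2(C^2+1)\varepsilon+\sum_{k\leq2N}(1-r^k)\|\sigma_k\| .
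\]
This proves Step 2.

\emph{Step 3: construction of $\lambda$.} By Step 2 and Lemma~\ref{lem:kernel}, there are $\xi,\eta\in\cK$ with $\operatorname{Re}\langle a\xi a^*,\eta\rangle\geq\frac12$ for all $a\in\cU(A)$. The element $\xi_0$ of least norm in the closed convex hull of the vectors $a\xi a^*$ is then nonzero and $A$-central. Write $\langle x\xi_0,\xi_0\rangle=\tau(xh)$, where $h\in L^1(M)_+$ commutes with $A$. The map $x\xi_0\mapsto xh^{1/2}$ identifies the sub-bimodule generated by $\xi_0$ with a sub-bimodule of $L^2(M)$. Hence $p$ acts nontrivially on $L^2(M)$.

On $L^2(M)$, right multiplication by $u^*$ implements $\beta_u$. So each $p_L$ commutes with the right action of $\cG$, and therefore acts as left multiplication by a projection of $M$. Composing $\mathsf P$ with this representation and with $\tau$ gives a $G$-invariant probability measure on the saturated subsets of $V$. It gives positive mass to the nonempty sets. Let $\lambda$ be its normalized restriction to them.

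If $\lambda(\{S:F\subseteq S\})>0$, then $\prod_{v\in F}p_v$ acts nontrivially on $L^2(M)$. For $L$ as in the statement, Lemma~\ref{lem:support} gives $p_L\geq\prod_{v\in F}p_v$. Lemma~\ref{lem:intertwine} finishes the proof.
\end{proof}

\begin{rmk}
Projections of $M$ which record intertwining into $B\rtimes L$, and which multiply as the subgroups intersect, were used by Houdayer, Popa and Vaes \cite{HPV}. Step 3 is in that spirit. Proposition~\ref{prop:position} needs the projections $p_L$ on all bimodules, before any intertwining is known.
\end{rmk}

\section{Cartan subalgebras and \cat cube complexes}

\subsection{Generalities}

Let $X$ be a finite dimensional \cat cube complex with visual boundary $\partial X$. We apply the location theorem to its $1$-skeleton. Thus $d(x,y)$ is the size of the set $\cW(x,y)$ of hyperplanes separating the vertices $x$ and $y$. A half-space $\fh$ has complement $\fh^*$ and bounding hyperplane $\hat\fh$. The action of $G$ is \textbf{essential} if an orbit goes arbitrarily deep into every half-space. In that case $X$ has countably many hyperplanes, and so countably many vertices.

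We use the following results of Caprace and Sageev \cite{CS}.
\begin{itemize}
\item $X$ has a canonical decomposition into finitely many irreducible factors. If $X$ is irreducible, the graph joining two hyperplanes when they do not cross is connected (Lemma 2.5 and Proposition 2.6).
\item If the action is essential, then for each $\fh$ there is $g$ with $g\fh\subsetneq\fh$ (Proposition 3.2).
\item If the action is essential and fixes no point of $\partial X$, then for each $\fh$ there is $g$ with $\fh^*\subsetneq g\fh$ (the Flipping Lemma).
\item If moreover $X$ is irreducible, is not a point, and has no invariant pair of points at infinity, then it has three pairwise disjoint half-spaces (Lemma 7.1 and Theorem 7.2).
\end{itemize}

The \textbf{Roller compactification} $Z$ is the closure of the vertex set $V$ in the compact space of orientations of the hyperplanes. For $x\in V$ and $z\in Z$, the set $\cW(x,z)$ still makes sense, and we put $[x,z]=\{y\in V:\cW(x,y)\subseteq\cW(x,z)\}$.

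\subsection{Main theorem}

The following formula belongs to the circle of ideas in \cite{PS,GH,Miz}. We need it equivariantly in the boundary point.

\begin{lem}\label{lem:cubefactor}
Every action on a countable finite dimensional \cat cube complex has a boundary factorization and has gates.
\end{lem}

\begin{proof}
Let $Y=V$. For $z\in Z$ and $y\in V$, let $n_z(y)$ be the number of hyperplanes adjacent to $y$ which separate $y$ from $z$. They cross pairwise, so $n_z(y)\leq\dim X$. Define
\[
\zeta_r^\pm(z,x)=\zeta_r(z,x)=\sum_{y\in[x,z]}r^{d(x,y)}(1-r^2)^{n_z(y)/2}\,\delta_y .
\]
This is equivariant, with Borel coordinates. We claim that it is a unit vector.

Order $\cW(x,z)$ by declaring $\hat\fh<\hat\fk$ if $\hat\fh$ separates $x$ from $\hat\fk$. Each element has finitely many predecessors, and incomparable elements cross. By Dilworth's theorem, $\cW(x,z)$ is a union of at most $\dim X$ chains. The map $y\mapsto\cW(x,y)$ is a bijection from $[x,z]$ to the finite downward closed subsets, and the complement of $\cW(x,y)$ has $n_z(y)$ minimal elements.

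Mark each element of $\cW(x,z)$ independently with probability $1-r^2$. Let $D$ be the largest downward closed set containing no mark. Almost surely each infinite chain of the decomposition contains a mark, so $D$ is finite. The probability that $D=\cW(x,y)$ is $r^{2d(x,y)}(1-r^2)^{n_z(y)}$. These numbers therefore sum to $1$, as claimed.

Let $m\in V$ be the median of $x$, $x'$ and $z$. Then $[x,z]\cap[x',z]=[m,z]$, and for $y$ in this set $d(x,y)+d(x',y)=d(x,x')+2d(m,y)$. Hence
\begin{equation}\label{eq:cubekernel}
\langle\zeta_r(z,x),\zeta_r(z,x')\rangle=r^{d(x,x')}\|\zeta_r(z,m)\|^2=r^{d(x,x')} .
\end{equation}
The chain decomposition shows that $[x,z]$ has at most $(j+1)^{\dim X}$ vertices at distance $j$ from $x$. Comparing coefficients of $r^k$ in \eqref{eq:cubekernel} thus expresses the indicator function of $\{d=k\}$ as a finite sum of Schur multipliers, a fact due to Mizuta \cite{Miz}.

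Finally, $G_v\cap G_w$ preserves the finite interval $[v,w]$. So saturated sets are convex in the $1$-skeleton. Nonempty convex sets of a median graph have unique, $1$-Lipschitz nearest point projections.
\end{proof}

The absence of an invariant mean on the hyperplanes was observed in \cite[Remark 4.12]{DTW}. We include a proof, since that remark is stated for proper actions.

\begin{lem}\label{lem:cubemean}
An essential action on $X$ with no finite orbit in $X\cup\partial X$ has no invariant mean on the set of hyperplanes, and no invariant mean at infinity.
\end{lem}

\begin{proof}
Suppose that $m$ is an invariant mean on the hyperplanes. Pass to the finite index subgroup preserving each irreducible factor, and then to a factor whose hyperplanes have positive mass. The hypotheses persist, so we may assume that $X$ is irreducible.

Let $f(\fh)$ be the mass of the set of hyperplanes contained in $\fh$. The Flipping Lemma gives $f(\fh^*)\leq f(\fh)$ for all $\fh$, so equality holds. If $\fk\subseteq\fh$, then
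\[
f(\fk)\leq f(\fh)=f(\fh^*)\leq f(\fk^*)=f(\fk).
\]
By irreducibility, $f$ is constant. Three pairwise disjoint half-spaces give $f\geq2f$, so $f=0$. Each hyperplane lies in some half-space, so $m$ has no atoms. Thus $m$-almost every hyperplane crosses any given one. By induction we find $\dim X+1$ pairwise crossing hyperplanes, which is impossible.

For a bounded function $\psi$ on the hyperplanes and a vertex $w\neq o$, let $\bar\psi(w)$ be the average of $\psi$ over $\cW(o,w)$, and put $\bar\psi(o)=0$. Then $\bar\psi$ is slowly oscillating, and $g\cdot\bar\psi-\overline{g\cdot\psi}$ tends to zero at infinity. So an invariant mean at infinity would give an invariant mean on the hyperplanes.
\end{proof}

\begin{thm}\label{thm:cube}
Let $G$ act essentially on a finite dimensional \cat cube complex $X$, with no finite orbit in $X\cup\partial X$. If $A\subseteq M$ is regular and amenable relative to $B$, then $A\prec_M B\rtimes(G_{\hat\fh_1}\cap\dots\cap G_{\hat\fh_n})$ for all hyperplanes $\hat\fh_1,\dots,\hat\fh_n$. If this intersection is finite, then $A\prec_M B$.
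\end{thm}

\begin{proof}
By Lemmas~\ref{lem:cubefactor} and~\ref{lem:cubemean}, Theorem~\ref{thm:location} provides a measure $\lambda$. Given a half-space $\fh$, choose $g$ with $g\fh\subsetneq\fh$. The events $\{S\subseteq g^k\fh\}$ have equal measure and decrease to the empty event, so they are null. Thus almost every $S$ meets both sides of each $\hat\fh_j$.

Since $V$ is countable, there is a finite set $F$ meeting both sides of each $\hat\fh_j$, with $\lambda(\{S:F\subseteq S\})>0$. The pointwise stabilizer of $F$ permutes the finitely many hyperplanes which separate points of $F$. So a finite index subgroup of it lies in $\bigcap_jG_{\hat\fh_j}$, and the first assertion follows. If this intersection is finite, then so is the pointwise stabilizer of $F$, and we may take $L=\{1\}$ in Theorem~\ref{thm:location}.
\end{proof}

\subsection{A few applications}

\begin{cor}\label{cor:cube}
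Let $G\acts X$ be as in Theorem~\ref{thm:cube}, and suppose that some finite set of hyperplanes has finite common stabilizer. Then $G$ is Cartan-rigid and $L(G)$ has no Cartan subalgebra.
\end{cor}

\begin{proof}
Take $B=L^\infty(\Omega)$ for a free ergodic p.m.p.\ action. Every Cartan subalgebra $A$ satisfies $A\prec_M B$, and so is unitarily conjugate to $B$. Now take $B=\mathbb C$. A Cartan subalgebra of $L(G)$ would satisfy $A\prec_M\mathbb C$, and so would not be diffuse. But $G$ is infinite, so every maximal abelian subalgebra of $L(G)$ is diffuse.
\end{proof}

\begin{exs}\label{ex:coxeter}
Let $H$ be an infinite finitely generated group, and let $W$ be the right-angled Coxeter group defined by a Cayley graph of $H$. The group $G=W\rtimes H$ acts essentially on the Davis complex of $W$, which is finite dimensional. The hyperplane of a generator $s$ has as stabilizer the subgroup generated by the star of $s$.

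If $s$ and $t$ are at distance at least $3$, their hyperplanes are strongly separated and have trivial common stabilizer. The element $st$ is then contracting \cite[Section 6]{CS}, and disjoint pairs $\{s,t\}$ give disjoint pairs of fixed points at infinity. So Corollary~\ref{cor:cube} applies, and $G$ is Cartan-rigid.

If $H$ has Serre's property FA, then so does $G$. Indeed, in an action on a tree the fixed sets of adjacent generators meet, so the point fixed by $s$ which is nearest to a given $H$-fixed point is itself $H$-fixed. Taking $H=\mathrm{SL}_3(\mathbb Z)$ gives a group which does not split and is not weakly amenable.
\end{exs}

\section{Relatively hyperbolic groups and Cartan subalgebras}

A \textbf{circuit} in a graph is an embedded cycle. A graph is \textbf{fine} if each edge lies in finitely many circuits of each length. We use Bowditch's definition \cite{Bow,Hru}: $G$ is \textbf{relatively hyperbolic} if it acts on a connected fine hyperbolic graph $X$ with finitely many edge orbits and finite edge stabilizers. The peripheral subgroups are the infinite vertex stabilizers. We call $G$ \textbf{non-elementary} if it has two loxodromic elements with no common fixed point in $\partial X$. This is the usual condition that $G$ is not virtually cyclic and the peripheral subgroups are proper.

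Let $V$ be the vertex set of $X$. By \cite[Section 8]{Bow}, the set $Z=V\cup\partial X$ has a natural compact Hausdorff topology, inducing the usual one on $\partial X$, and every vertex is joined to every point of $Z$ by a geodesic.

Let $\tilde X$, with vertex set $\tilde V$, be obtained by attaching a ray at each vertex of $X$. We identify $z\in V$ with the end of its ray, so that $Z$ is a subset of $\partial\tilde X$. No new circuits are created. Since $X$ has finitely many edge orbits, the number of circuits of a given length through an edge is uniformly bounded.

The next lemma is a form of the conical thinness of triangles; compare \cite{Dah}.

\begin{lem}\label{lem:conical}
There is a constant $\ell$ with the following property. In a geodesic triangle of $\tilde X$ with at most one ideal vertex, every edge $e$ of one side either lies on another side, or lies on a circuit of length at most $\ell$ which contains an edge of another side.
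\end{lem}

\begin{proof}
Choose an integer $\delta\geq1$ such that all these triangles are $\delta$-slim. Suppose that $e$ is not on the other two sides. From each endpoint of $e$, follow its side away from $e$ for $10\delta$ steps, stopping if a corner is reached. If no corner is reached, continue by a path of length at most $\delta$ to another side. This gives disjoint paths $\gamma^\pm$, ending at vertices $q^\pm$ of the other two sides. Both paths lie within $23\delta$ of $q^+$.

If $q^+$ and $q^-$ are on the same side, join them along it. Otherwise, walk from $q^+$ toward the common corner of those two sides. If we reach it within $50\delta$ steps, return to $q^-$ along the second side. If not, slimness gives, after $50\delta$ steps, a bridge of length at most $\delta$ to the second side; cross it and return to $q^-$. The bridge is disjoint from $\gamma^\pm$.

We have joined the endpoints of $e$ by a path of bounded length which avoids $e$. Any embedded subpath with the same endpoints uses an edge of another side, because $\gamma^+$, $\gamma^-$ and the bridge are pairwise disjoint. Adding $e$ gives the circuit.
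\end{proof}

The following proof adapts Ozawa's construction for hyperbolic graphs of bounded degree \cite{Oz08}, with cones in place of metric neighborhoods.

\begin{lem}\label{lem:finefactor}
The action $G\acts X$ has a boundary factorization.
\end{lem}

\begin{proof}
Fix $z\in Z$. For $x\in V$, let $C(x)\subseteq\tilde V$ consist of the vertices which lie on a geodesic ray from $x$ to $z$, or on a circuit of length at most $\ell$ sharing an edge with such a ray. Put $D=2\ell+4$ and, for $k\in\mathbb Z$,
\[
T_k(x)=\{w\in C(x):k-D\leq d(x,w)\leq k\}.
\]
For $x,y\in V$ and $n\geq0$, let $I_n(x,y)$ be the set of $k$ with $T_k(x)\cap T_{n-k}(y)\neq\emptyset$. We check the following, with constants independent of $z$.
\begin{enumerate}
\item[(a)] The sets $T_k(x)$ have uniformly bounded size.
\item[(b)] $I_n(x,y)\neq\emptyset$ if and only if $d(x,y)\leq n$.
\item[(c)] $I_n(x,y)$ has diameter at most some integer $D'$.
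\end{enumerate}

(a): Fix one ray $\gamma$ from $x$ to $z$. By Lemma~\ref{lem:conical} for bigons, each $w\in T_k(x)$ is linked to an edge of $\gamma$ by a chain of at most two circuits of length at most $\ell$, consecutive ones sharing an edge. That edge of $\gamma$ is at distance $k+O(1)$ from $x$. So there are boundedly many possibilities for $w$.

(b): One direction is the triangle inequality. For the other, let $n\geq d(x,y)$. It suffices to find $w\in C(x)\cap C(y)$ with $n-D\leq d(x,w)+d(y,w)\leq n$, since then $n-d(y,w)\in I_n(x,y)$. Fix a geodesic $[x,y]$. By Lemma~\ref{lem:conical}, each of its edges has both endpoints in $C(x)$ or both in $C(y)$. So its last vertex in $C(x)$ also lies in $C(y)$. This vertex works if $n\leq d(x,y)+D$.

Otherwise, let $(x_j)$ be a geodesic ray from $x$ to $z$. The numbers $j+d(y,x_j)$ start at $d(x,y)$ and increase to infinity in steps of at most $2$. Choose $j$ for which this number is $n-1$ or $n$. Then $x_j$ is at distance more than $\ell+1$ from $[x,y]$. By Lemma~\ref{lem:conical}, $x_j\in C(y)$, and we take $w=x_j$.

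(c): Let $b$ be a Busemann function at $z$. For $w\in C(x)$, the number $d(x,w)$ differs from $b(x)-b(w)$ by a bounded amount. So for $k\in I_n(x,y)$, the number $k-(n-k)$ differs from $b(x)-b(y)$ by a bounded amount.

Now let $Y$ be the set of finite subsets of $\{0,\dots,D'\}\times\tilde V$ which meet $\{0\}\times\tilde V$. Each stabilizer in $Y$ has a finite orbit on $V$. For $k,l\geq0$, put
\begin{align*}
E^+_k(x)&=\{(j,w):0\leq j\leq D',\ w\in T_{k+j}(x)\},\\
E^-_l(y)&=\{(j,w):0\leq j\leq D',\ w\in T_{l-j}(y)\},
\end{align*}
and define vectors in $\ell^2(Y)$ by
\[
\theta^+_k(x)=\sum_{F\in Y,\ F\subseteq E^+_k(x)}\delta_F,\qquad
\theta^-_l(y)=\sum_{F\in Y,\ F\subseteq E^-_l(y)}(-1)^{|F|+1}\delta_F .
\]
By (a), these vectors are uniformly bounded. By inclusion--exclusion, $\langle\theta^+_k(x),\theta^-_l(y)\rangle$ equals $1$ if $k\in I_{k+l}(x,y)$ and none of $k+1,\dots,k+D'$ belongs to this set. It equals $0$ otherwise. By (c), the value is $1$ exactly when $k=\max I_{k+l}(x,y)$. Hence (b) gives
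\[
\sum_{k+l=n}\langle\theta^+_k(x),\theta^-_l(y)\rangle=1_{\{d(x,y)\leq n\}} .
\]
This proves condition (1) of Definition~\ref{def:factorization}. Set
\[
\zeta^\pm_r(z,x)=(1-r)^{1/2}\sum_{k\geq0}r^k\theta^\pm_k(x).
\]
The vectors $\theta^\pm_k(x)$ and $\theta^\pm_{k'}(x)$ are orthogonal when $|k-k'|>D$. So $\|\zeta^\pm_r\|^2$ is at most a constant times $(1-r)\sum_kr^{2k}\leq1$. Moreover,
\[
\langle\zeta^+_r(z,x),\zeta^-_r(z,y)\rangle=(1-r)\sum_{n\geq d(x,y)}r^n=r^{d(x,y)} .
\]

The construction is equivariant. For measurability, since $V$ is countable, it is enough to show that the endpoints in $\partial X$ of rays from $x$ through a given edge form a closed set. Suppose that such rays $\gamma_n$ have endpoints $z_n\to z$. By Lemma~\ref{lem:conical}, any fixed initial length of $\gamma_n$ lies in the cone $C(x)$ of $z$ for large $n$. By (a), a subsequence converges to a ray in this cone. That ray passes through the given edge and ends at $z$.
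\end{proof}

\begin{thm}\label{thm:relhyp}
Let $G$ be a non-elementary relatively hyperbolic group. If $A\subseteq M$ is regular and amenable relative to $B$, then $A\prec_M B$. In particular, $G$ is Cartan-rigid and $L(G)$ has no Cartan subalgebra.
\end{thm}

\begin{proof}
In a fine graph, two vertices are joined by finitely many geodesics. So the common stabilizer of two distinct vertices virtually fixes an edge, and is finite. A nonempty saturated set is therefore a singleton or all of $V$. In particular, the action has gates.

Suppose that $m$ is an invariant mean at infinity. Let $g_1,g_2$ be loxodromic elements with disjoint pairs of fixed points. The visual metric construction on $X\cup\partial X$ \cite[Section 5]{Vai} gives slowly oscillating functions $f_1,f_2\colon V\to[0,1]$, with $f_1+f_2\leq1$, such that $f_j=1$ on a neighborhood of the two fixed points of $g_j$. By north--south dynamics, the support of $1-f_j$ has infinitely many pairwise disjoint translates under powers of $g_j$. Hence $m(f_1)=m(f_2)=1$, a contradiction.

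Together with Lemma~\ref{lem:finefactor}, this shows that Theorem~\ref{thm:location} applies. All vertex orbits are infinite, so the invariant measure $\lambda$ gives no mass to singletons. Thus $S=V$ almost surely. Taking $F$ to be a pair of distinct vertices and $L=\{1\}$ gives $A\prec_M B$. The last assertions follow as in Corollary~\ref{cor:cube}.
\end{proof}

\begin{rmk}
The argument does not cover all acylindrically hyperbolic groups. Lemma~\ref{lem:finefactor} depends on the finiteness of cones, and we have no boundary factorization for a general acylindrical action.
\end{rmk}

\end{document}
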